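\documentclass[11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{subsection}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\M}{\mathsf{M}_r}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem*{THM}{Main Theorem}
\newtheoremstyle{notitle}{12pt}{12pt}{\itshape}{}{\bfseries}{}{ }{\thmnumber{(\textup{#2})}}
\theoremstyle{notitle}
\newtheorem{Statement}[equation]{}

\title[Entire curves in $\P^n\setminus H$: an elementary proof]
{Effective degeneracy of entire curves\\ in hypersurface complements:\\ an elementary proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

This note gives a short proof of Darondeau's theorem \cite{Dar} on entire curves that avoid a generic projective hypersurface of large degree. Here \textsl{generic} refers to a non-empty Zariski open set of hypersurfaces. The proof yields a polynomial bound on the degree:

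\begin{THM}[Degeneracy in codimension two]
Let $H\subset\P^n$ be a generic smooth hypersurface of degree
\[
  d>6\,n^6 .
\]
Then some algebraic subset $Z\subset\P^n$ of codimension at least two contains the image of every non-constant holomorphic map $\C\to\P^n\setminus H$.
\end{THM}

The theorem of \cite{Dar} is the same statement for $d\geq(5n)^2n^n$. It is covered in every dimension, because $6n^6<25n^{n+2}$. This is clear for $n\geq4$, and for $n=1,2,3$ it reads $6<25$, $384<400$, $4374<6075$. The case $n=1$ is Picard's theorem, so we assume $n\geq2$.

\medskip

Dimensions $2$ and $3$ were treated before \cite{Dar}; see \cite{Rou2,Rou3}. Its estimates were later refined by Merker and Ta \cite{MT}. Siu \cite{Siu} excludes all entire curves when $d$ is large enough, and Brotbek and Deng \cite{BD} do so for $d\geq(n+2)^{n+3}(n+1)^{n+3}$. For curves drawn inside a hypersurface, polynomial bounds are due to B\'erczi and Kirwan \cite{BK}, with a simpler proof by Cadorel \cite{Cad}. Both combine Morse inequalities and intersection theory on a jet space with the vector fields of \cite{Mer,DarV}. Recently Guo, Hou and Xie \cite{GHX} reached the sharp bound $d\geq2n+1$ for complements in large dimension, by a long analytic argument. Their conclusion concerns almost every $H$ rather than a Zariski open set.

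\medskip

Our plan is that of Siu \cite{Siu}, itself inspired by Clemens, Ein and Voisin: produce one differential equation by linear algebra, then differentiate it along \textsl{slanted vector fields}, which move the hypersurface together with the jet. We bound the number of differentiations by the weight, as Diverio, Merker and Rousseau do \cite{DMR}, and we reach codimension two by removing common factors, as Diverio and Trapani do \cite{DT}.

Two changes make the argument short. First, the differential equation is an auxiliary polynomial in the manner of Thue and Siegel, required to vanish \emph{to high order along the jets of $H$}. One comparison of unknowns and equations then replaces the Demailly tower, the Morse inequalities, the residue formula and the coefficient estimates of \cite{Dar}. Second, in homogeneous coordinates all the necessary vector fields come from one \emph{division by a linear form}. For jets of order $k$ they raise degrees by $k+1$, which plays the role of the pole orders $k^2+2k$ of \cite{Mer} and $5k-2$ of \cite{DarV}. Beyond basic algebraic geometry and function theory, the only result quoted is Nevanlinna's lemma on the logarithmic derivative.

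Section~1 derives the Main Theorem from the existence of the auxiliary polynomial. Section~2 constructs this polynomial under a numerical condition. Section~3 checks the condition, and shows that other parameters exclude all entire curves from a degree $O(n^3\log^2n)$ onwards.

\section{Degeneracy of entire curves}

\subsection{Jets in homogeneous coordinates}
Fix integers $d>k\geq1$. Let $S$ be the vector space of forms of degree $d$ in $X=(X_0,\dots,X_n)$. A form $F\in S$ is \textsl{smooth} if its gradient $\nabla F$ vanishes only at the origin. Put
\[
  A=\C[t]/(t^{k+1}),\qquad J=A^{n+1}.
\]
A \textsl{jet} $\gamma\in J$ has components
\[
  \gamma_i=x_i+x_{i,1}\,t+\dots+x_{i,k}\,t^k\qquad(0\leq i\leq n).
\]
Its \textsl{base point} is $x=(x_0,\dots,x_n)$, and the $x_{i,j}$ are its \textsl{jet coordinates}. It is \textsl{regular} if $x$ and $(x_{0,1},\dots,x_{n,1})$ are linearly independent. The jet of a holomorphic map $f\colon\C\to\C^{n+1}$ at $\tau$ is $f_{[k]}(\tau)=f(\tau+t)\bmod t^{k+1}$.

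A polynomial $P\in\C[S\times J]$ has \textsl{degree} $m$ if $P(F,\lambda\gamma)=\lambda^mP(F,\gamma)$ for all $\lambda\in\C$. Its \textsl{weight} is the largest weight of its monomials, where $x_{i,j}$ has weight $j$ and $x_i$ has weight $0$. The coefficients of $F$ count neither in the degree nor in the weight.

\subsubsection*{Jets of the universal hypersurface}
Define polynomials $\Phi_j$ of degree $d$ on $S\times J$ by
\[
  F(\gamma)=\Phi_0+\Phi_1t+\dots+\Phi_kt^k\in A,
\]
let $(\Phi)$ be the ideal that they generate, and put
\[
  \V=\{(F,\gamma):\ F(\gamma)=0,\ \nabla F(x)\neq0\}.
\]
The polynomial $\Phi_0=F(x)$ is irreducible, being linear in $F$ with coprime coefficients. For $j\geq1$,
\begin{equation}\label{eq:triangular}
  \Phi_j=\sum_i\partial_iF(x)\,x_{i,j}
  +\bigl(\text{a polynomial in $F$, $x$ and the $x_{i,l}$ with $l<j$}\bigr).
\end{equation}
Hence $\V$ is a tower of affine bundles over a dense open subset of the hypersurface $\{\Phi_0=0\}\subset S\times\C^{n+1}$, and is therefore irreducible. By \eqref{eq:triangular} again, $\Phi_0,\dots,\Phi_k$ are part of a local coordinate system at each point of $\V$.

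Let $\I_s$ be the ideal of polynomials whose partial derivatives of order less than $s$ all vanish on $\V$. By irreducibility, this can be tested on any non-empty Zariski open subset of $\V$. In view of the local coordinates just found, $P\in\I_s$ if and only if $P\in(\Phi)^s$ in the local ring of every point of $\V$.

\subsection{Vanishing along entire curves}
The projection from $\{F=1\}\subset\C^{n+1}$ to $\P^n\setminus\{F=0\}$ is an unramified covering. Every entire curve in the complement of $\{F=0\}$ thus lifts to an entire solution of $F(f)=1$.

The next statement is a form of the classical vanishing theorem for jet differentials \cite{GG,Dem,SY}, and its proof follows Bloch's method. Write $\M$ for the mean value on the circle $|\tau|=r$. The lemma on the logarithmic derivative \cite[Theorem~3.1]{Hay} states that, for $h$ entire and non-constant and $j\geq1$,
\begin{equation}\label{eq:ldl}
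  \M\log^+|h^{(j)}/h|=o\bigl(\M\log^+|h|\bigr)
\end{equation}
as $r\to\infty$ outside a set of finite measure.

\begin{Statement}\label{st:vanishing}
Let $F$ be smooth, and let $f\colon\C\to\C^{n+1}$ be a non-constant holomorphic map with $F(f)=1$. If $P\in\I_s$ has degree $m<sd$, then $P(F,f_{[k]})\equiv0$.
\end{Statement}

\begin{proof}
Fix $F$ and work in $\C[J]$. At a jet with $x\neq0$, either $(F,\gamma)\in\V$ or some $\Phi_j$ is a unit. In both cases $P\in(\Phi)^s$ locally. So the ideal $((\Phi)^s:P)$ has no zero outside $\{x=0\}$, and the Nullstellensatz gives $N\geq sd$ such that $x_i^NP\in(\Phi)^s$ for all $i$. Taking homogeneous parts,
\[
  x_i^NP\equiv G_i\,\Phi_0^s\mod(\Phi_1,\dots,\Phi_k),
  \qquad\deg G_i=N+m-sd .
\]
Along $f_{[k]}$ we have $\Phi_0=1$ and $\Phi_1=\dots=\Phi_k=0$. The entire function $g=P(F,f_{[k]})$ therefore satisfies $f_i^Ng=G_i(f_{[k]})$.

Put $\|f\|=\max_i|f_i|$. Let $\Lambda$ be the maximum of $1$ and of the $|f_i^{(j)}/f_i|$, for $f_i$ non-constant and $1\leq j\leq k$. All coordinates of $f_{[k]}$ are bounded by $\Lambda\|f\|$. Choosing at each point an index with $|f_i|=\|f\|$, we get, for a constant $C$,
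\begin{equation}\label{eq:pointwise}
  |g|\,\|f\|^{sd-m}\leq C\Lambda^N .
\end{equation}

Let $T(r)=\M\log\|f\|$. Since $F(f)=1$, the norm $\|f\|$ is bounded away from $0$, so $\M\log^+|f_i|\leq T(r)+O(1)$. It follows that $T(r)\to\infty$ and, by \eqref{eq:ldl}, that $\M\log\Lambda=o(T(r))$ outside a set of finite measure. If $g\not\equiv0$, then $\M\log|g|$ is bounded below for $r\geq1$, by Jensen's formula. Averaging the logarithm of \eqref{eq:pointwise} then gives $(sd-m)\,T(r)\leq o(T(r))$, which is impossible.
\end{proof}

\subsection{Slanted vector fields}
Call a polynomial vector field on $S\times J$ \textsl{admissible} if it raises degrees by $k+1$ and maps $(\Phi)$ into itself. By the Leibniz rule in the local rings of the points of $\V$, such a field maps $\I_s$ into itself.

\begin{Statement}\label{st:fields}
The admissible vector fields span the tangent space of $S\times J$ at every point $(F,\gamma)$ such that $\gamma$ is regular and $F(x)\neq0$.
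\end{Statement}

\begin{proof}
\emph{Division by a linear form.}
For a linear form $\ell$, a monomial $M$ and indices $i_0,\dots,i_k$, consider
\begin{equation}\label{eq:K}
  K(x,X)=M(X)\prod_{\nu=0}^{k}\bigl(\ell(x)X_{i_\nu}-x_{i_\nu}\ell(X)\bigr).
\end{equation}
It vanishes to order at least $k+1$ at $X=x$, so $K(x,\gamma)=0$ in $A$. Modulo $\ell(X)$ it equals $\ell(x)^{k+1}MX_{i_0}\cdots X_{i_k}$. Choose a factorization $MX_{i_0}\cdots X_{i_k}$ of each monomial of degree $d+1$, and extend linearly. This attaches to every form $B$ of degree $d+1$ a polynomial $D_\ell B$ of bidegree $(k+1,d)$ in $(x,X)$, linear in $B$, such that
\begin{equation}\label{eq:division}
  \ell(X)\,D_\ell B=\ell(x)^{k+1}B-\bigl(\text{a linear combination of products \eqref{eq:K}}\bigr).
\end{equation}
The element
\[
  \rho_\ell=\sum_{j=0}^k\ell(x)^{k-j}\bigl(\ell(x)-\ell(\gamma)\bigr)^j\in A
\]
is polynomial of degree $k$ in $\gamma$, and $\ell(\gamma)\rho_\ell=\ell(x)^{k+1}$. Setting $X=\gamma$ in \eqref{eq:division} gives
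\begin{equation}\label{eq:rho}
  (D_\ell B)(x,\gamma)=\rho_\ell\,B(\gamma),
\end{equation}
first where $\ell(x)\neq0$, then everywhere by continuity.

\emph{Three families of fields.}
Let $e_0,\dots,e_n$ be the standard basis of $\C^{n+1}$. Write vector fields as pairs $(\dot F,\dot\gamma)\in S\times J$, and consider
\begin{align*}
  &\text{(a)}\quad\bigl(K,\ 0\bigr),\qquad\text{with $K$ as in \eqref{eq:K}, of degree $d$ in $X$;}\\
  &\text{(b)}\quad\bigl(D_\ell(X_0F),\ 0\bigr);\\
  &\text{(c)}\quad\bigl(-D_\ell(X_0^2\,\partial_iF),\ \rho_\ell\,\gamma_0^2\,e_i\bigr),\qquad 0\leq i\leq n.
\end{align*}
The family (a) is classical \cite{Siu,Pau,Mer}. In each case $\dot F$ has degree $k+1$, and in (c) the component $\dot\gamma$ has degree $k+2$. So these fields raise degrees by $k+1$. They send $F(\gamma)$ to $\dot F(\gamma)+\nabla F(\gamma)\cdot\dot\gamma$, which by \eqref{eq:rho} equals $0$, $\rho_\ell\gamma_0F(\gamma)$ and $0$ respectively. They are therefore admissible.

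\emph{Generation.}
Linear changes of coordinates preserve admissibility, so we may assume that $x=e_0$ at the given point. Put $z_i=X_i/X_0$ for $1\leq i\leq n$, and identify $S$ with the polynomials of degree at most $d$ in $z$. Let $R=\C[z]/(z)^{k+1}$. Take $\ell=X_0-c_1X_1-\dots-c_nX_n$ with $c\in\C^n$, so that $\ell(x)=1$. The elements
\[
  \frac{X_0}{\ell}=\frac1{1-c\cdot z}=\sum_{|\alpha|\leq k}\frac{|\alpha|!}{\alpha!}\,c^\alpha z^\alpha\qquad(c\in\C^n)
\]
span $R$, because a linear form that kills them for all $c$ kills each $z^\alpha$.

The fields (a) with $\ell=X_0$ give all the monomials in the kernel of $S\to R$. By \eqref{eq:division}, the fields (b) have images $F/(1-c\cdot z)$ in $R$. These span $R$, since $F(x)\neq0$ makes $F$ a unit of $R$. Hence (a) and (b) span $S\times\{0\}$.

As $\gamma$ is regular, the ring homomorphism $R\to A$, $z_i\mapsto\gamma_i/\gamma_0$, is onto. So the elements $\gamma_0/\ell(\gamma)=\rho_\ell\gamma_0$ span $A$. Since $\gamma_0$ is a unit, the second components of the fields (c) span $J$.
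\end{proof}

\subsection{Proof of the Main Theorem}

\subsubsection*{The auxiliary polynomial}
The following statement is proved in Sections~2 and~3.

\begin{Statement}\label{st:existence}
Let $d>6n^6$ and $k=2n$. There exist $s\geq1$ and a non-zero $P\in\I_s$, of degree $m$ and of weight at most $w$, such that
\[
  m+(k+1)\,w<sd .
\]
\end{Statement}

\subsubsection*{Repeated differentiation}
The vector fields turn the vanishing \eqref{st:vanishing} into vanishing to high order.

\begin{Statement}\label{st:order}
Let $F$ and $f$ be as in \eqref{st:vanishing}, and suppose that $f_{[k]}(\tau)$ is regular. If $P\in\I_s$ is non-zero of degree $m$, its order of vanishing $\mu$ at the point $p=(F,f_{[k]}(\tau))$ of $S\times J$ satisfies
\[
  m+(k+1)\,\mu\geq sd .
\]
\end{Statement}

\begin{proof}
For any vector fields $\mathsf v_1,\dots,\mathsf v_\mu$, the number $(\mathsf v_1\cdots\mathsf v_\mu P)(p)$ is the value of the non-zero multilinear form $\mathrm{d}^\mu P_p$ on $\mathsf v_1(p),\dots,\mathsf v_\mu(p)$. By \eqref{st:fields}, it is non-zero for some admissible fields. The polynomial $\mathsf v_1\cdots\mathsf v_\mu P$ then lies in $\I_s$, has degree $m+(k+1)\mu$, and does not vanish at $p$. By \eqref{st:vanishing}, its degree is at least $sd$.
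\end{proof}

\subsubsection*{The degeneracy locus}
Take $P$ as in \eqref{st:existence}. Expand it in monomials in the jet coordinates, and call $c_\nu(F,x)$ the coefficients. They are homogeneous in $x$.

Suppose that an irreducible polynomial $g(F,x)$, not proportional to $\Phi_0$, divides all the $c_\nu$. Then $g$ is homogeneous in $x$ and does not vanish identically on $\V$. So $P/g$ lies in $\I_s$ and again satisfies \eqref{st:existence}. After finitely many such divisions, no factor of this kind is left. The set
\[
  \{(F,[x])\in S\times\P^n:\ F(x)\neq0,\ \ c_\nu(F,x)=0\text{ for all }\nu\}
\]
then has codimension at least two, and so has its Zariski closure. For generic $F$, the form $F$ is smooth and the fibre $Z\subset\P^n$ of this closure over $F$ has codimension at least two (it may be empty).

Fix such an $F$. Take a non-constant entire curve in $\P^n\setminus\{F=0\}$, and lift it to $f$ with $F(f)=1$. The jet $f_{[k]}(\tau)$ is regular for all $\tau$ outside a discrete set. Suppose that $[f(\tau)]\notin Z$ for one such $\tau$. With $F$ and $x=f(\tau)$ fixed, $P$ is a non-zero polynomial in the jet coordinates, of total degree at most $w$. Its order $\mu$ at $(F,f_{[k]}(\tau))$ is therefore at most $w$, and \eqref{st:order} contradicts \eqref{st:existence}. Thus $[f(\tau)]\in Z$ for a dense set of $\tau$, hence for all $\tau$.\qed

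\section{Existence of the auxiliary polynomial}

We solve a linear system over the field $\K=\C(S)$ of rational functions of $F$. Let $N_r(w)$ be the number of monomials of weight at most $w$ in $rk$ variables, of which $r$ have weight $j$ for each $j=1,\dots,k$. It counts the lattice points of a dilated simplex, so
\[
  N_r(w)\sim\frac{w^{rk}}{(rk)!\,(k!)^r}\qquad(w\to\infty).
\]
Let $a$ be the coefficient of $X_n^d$ in $F$, and let $\V^\circ\subset\V$ be the non-empty Zariski open subset where $a\,x_0\,\partial_nF(x)\neq0$.

\subsection{Equations for vanishing on the jets of the hypersurface}
A curve in the cone $\{F=0\}$ depends on $n$ functions instead of $n+1$. This has the following consequence.

\begin{Statement}\label{st:conditions}
On the space of polynomials $Q\in\K[J]$ of degree $m$ and weight at most $w$, there is a system of at most
\[
  d\,\binom{m+w(d-2)+n-1}{n-1}\,N_n(w)
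\]
homogeneous $\K$-linear equations, all of whose solutions in $\C[S\times J]$ vanish on $\V$.
\end{Statement}

\begin{proof}
Introduce variables $u_{i,j}$ of weight $j$, for $0\leq i<n$ and $j\geq1$, and the derivation
\[
  \mathsf D=\sum_{i<n}u_{i,1}\Bigl(\partial_nF(x)\frac{\partial}{\partial x_i}-\partial_iF(x)\frac{\partial}{\partial x_n}\Bigr)
  +\sum_{i<n,\ j\geq1}u_{i,j+1}\frac{\partial}{\partial u_{i,j}} .
\]
It raises the weight by $1$ and the degree in $x$ by at most $d-2$. The substitution
\begin{equation}\label{eq:substitution}
  x_{i,j}=\mathsf D^jx_i/j!\qquad(0\leq i\leq n,\ 1\leq j\leq k)
\end{equation}
therefore turns $Q$ into a polynomial $\widetilde Q(x,u)$ of degree at most $m+w(d-2)$ in $x$, and of weight at most $w$ in the $u_{i,j}$ with $j\leq k$.

Every $(F,\gamma)\in\V^\circ$ satisfies \eqref{eq:substitution} for some values of the $u_{i,j}$. Indeed, by the implicit function theorem and \eqref{eq:triangular}, $\gamma$ is the jet of a germ $g(t)$ with $F(g)\equiv0$. Put $u_i=g_i'/\partial_nF(g)$ for $i<n$. Then $g_n'=-\sum_{i<n}u_i\,\partial_iF(g)$, so $\mathsf D$ acts as $d/dt$ along $x=g(t)$, $u_{i,j}=u_i^{(j-1)}(t)$.

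Now set $x_0=1$ and divide $\widetilde Q$ by $F(1,x_1,\dots,x_n)$, viewed as a polynomial in $x_n$ with leading coefficient $a$. The division increases neither the total degree in $x$ nor the weight. The remainder has degree less than $d$ in $x_n$, degree at most $m+w(d-2)$ in $x_1,\dots,x_{n-1}$, and weight at most $w$. Its coefficients are $\K$-linear in $Q$, and we equate them to zero.

If $Q\in\C[S\times J]$ is a solution, the only denominators in the quotient are powers of $a$, so $Q$ vanishes on $\V^\circ\cap\{x_0=1\}$. By homogeneity it vanishes on $\V^\circ$, hence on $\V$.
\end{proof}

\subsection{More unknowns than equations}
Put $\Pi=(nk+1)(nk+2)\cdots(nk+k)$.

\begin{Statement}\label{st:count}
Let $k,\omega,b$ be positive integers such that
\begin{equation}\label{eq:criterion}
  (k+1)\,\omega^k>n\,b^n\,(\omega+1)^{n-1}\,\Pi .
\end{equation}
For every $d>k$ and every large multiple $s$ of $b$, there is a non-zero $P\in\I_s$ of degree $m=sd/b+\omega s$ and of weight at most $w=\omega s$.
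\end{Statement}

\begin{proof}
The unknowns are the coefficients of $P$, taken in $\K$. A monomial of weight at most $w$ in the jet coordinates has degree at most $w$. It is completed to degree $m$ by the monomials in $x$ of some degree $\geq sd/b$. So the number of unknowns is at least
\[
  U=\binom{sd/b+n}{n}\,N_{n+1}(w).
\]

By \eqref{eq:triangular}, near a point of $\V^\circ$ the manifold $\V$ is a graph $y=\varphi$, where $y=(x_n,x_{n,1},\dots,x_{n,k})$ and $\varphi$ is a function of the other coordinates. Taylor expansion in $y-\varphi$ shows that $P\in\I_s$ as soon as its derivatives of order less than $s$ \emph{with respect to $y$} vanish on $\V$. There are $\binom{s+k}{k+1}$ such derivatives. Each is homogeneous of degree at most $m$ and has weight at most $w$. Since $m+w(d-2)\leq(\omega+1)sd$, applying \eqref{st:conditions} to all of them gives at most
\[
  E=\binom{s+k}{k+1}\;d\,\binom{(\omega+1)sd+n-1}{n-1}\,N_n(w)
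\]
equations. As $s\to\infty$,
\[
  \frac UE\sim
  \frac{(sd)^n}{b^n\,n!}\cdot
  \frac{(k+1)!\,(n-1)!}{s^{k+1}\,d\,\bigl((\omega+1)sd\bigr)^{n-1}}\cdot
  \frac{(\omega s)^k}{k!\,\Pi}
  =\frac{(k+1)\,\omega^k}{n\,b^n\,(\omega+1)^{n-1}\,\Pi}>1 .
\]
For large $s$ the system thus has a non-zero solution over $\K$. Clearing its denominators gives $P$.
\end{proof}

\section{Choice of the parameters}

\subsection{Proof of the existence statement}
To prove \eqref{st:existence}, take
\[
  k=2n,\qquad\omega=n^5,\qquad b=2 .
\]
For $n=2$ we have $\Pi=9\cdot10\cdot11\cdot12$, and \eqref{eq:criterion} reads $5\,242\,880>3\,136\,320$.

Let $n\geq3$. Since $k+1>2n$ and $(\omega+1)^{n-1}<2\omega^{n-1}$, it suffices to check that $\omega^{n+1}\geq2^n\,\Pi$. By the inequality of arithmetic and geometric means,
\[
  \Pi\leq\bigl(2n^2+n+\tfrac12\bigr)^{2n}\leq(6n^4)^n .
\]
So it is enough that $n^5\geq(12/n)^n$. This holds because $(12/n)^n\leq e^{12/e}<3^5$.

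Thus \eqref{st:count} applies for all $n\geq2$. For $d>6n^6$, the polynomial it provides satisfies
\[
  \frac{m+(k+1)w}{s}=\frac d2+(2n+2)\,n^5\leq\frac d2+3n^6<d .
\]
This proves \eqref{st:existence} and completes the proof of the Main Theorem.\qed

\subsection{A complement: no entire curve at all}
Bounding the order of vanishing by the degree instead of the weight, an idea mentioned in the introduction of \cite{Siu}, removes the set $Z$.

\begin{Statement}
Let $q$ be the least positive integer such that $2^q\geq4qn(n+1)(qn+2)$, and let $d_n$ be the right-hand side, so that $d_n=O(n^3\log^2n)$. If $H\subset\P^n$ is generic of degree $d>d_n$, every holomorphic map $\C\to\P^n\setminus H$ is constant.
\end{Statement}

\begin{proof}
Take $k=qn$, $\omega=2(n+1)k$ and $b=2(k+2)$, so that $b\omega=d_n$. The inequalities
\[
  n<k+1,\qquad b^n(\omega+1)^{n-1}\leq(b\omega)^n\leq2^k,\qquad\Pi\leq(\omega/2)^k
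\]
give \eqref{eq:criterion}. The polynomial $P$ of \eqref{st:count} satisfies $(k+2)\,m=s(d+d_n)/2<sd$. A generic $F$ is smooth, and $P(F,\cdot)$ is a non-zero polynomial of degree $m$. So $P$ has order $\mu\leq m$ at every point $(F,\gamma)$, and a non-constant entire curve would contradict \eqref{st:order}.
\end{proof}

\end{document}
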